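\documentclass[11pt]{article}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{Vol}

\title{Optimal Exponents for Universal Containment Bounds\\ and Pisier's Dichotomy via Random Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We ask which symmetric convex bodies $K\subseteq\R^d$ can be tested for approximate containment in an unknown body with few membership queries. Equivalently, we ask which bodies are close to a polytope with $N$ vertices when $r=d/\log N$ is large. Pisier's dichotomy conjecture, settled very recently, says that such a polytope has a linear image of unbounded dimension that is close to a cross-polytope. We find the optimal exponent of this dimension and show that it undergoes a phase transition.

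\smallskip\noindent
If $\log r\le c\sqrt{\log d}$, then for every fixed $\theta>0$ there is such an image of dimension $\Omega(r^{1-\theta})$ with constant distortion, and $O(r)$ cannot be exceeded in general. If $\log r\gg\sqrt{\log d}$, the optimal dimension is only $r^{1/2+o(1)}$. The proof samples independent vertices from the cone measure and linearizes a functional that norms their sum.

\smallskip\noindent
As a consequence we obtain a query lower bound for \emph{every} symmetric inner body. If its largest approximate cross-polytope image has dimension $k\le\exp(c\sqrt{\log d})$, then constant-factor containment needs $\exp(\Omega(d/k^{1+\theta}))$ queries. For larger $k$ the bound is $\exp(\Omega(d/k^{2}))$. The exponents $1$ and $2$ are optimal on the two sides of the transition.
\end{abstract}

\section{Introduction}

Fix a convex body $K\subseteq\R^d$ and a factor $s\ge1$. In the problem $(K,Q)$\textsc{-Gap-Containment}, an algorithm has a membership oracle for a convex body $Q$ and must output a true statement among ``$K\subseteq Q$'' and ``$sK\not\subseteq Q$''. Eisenbrand, Rothvoss, Russo and Skorupinski~\cite{ERRS} showed that the best factor with polynomially many queries is $\Theta(\sqrt{d/\log d})$ when $K$ is a zonotope. Their lower bound is \emph{universal}: no zonotope is easier than any other. They also showed that the query complexity equals, up to polynomial factors, the number of vertices needed for a polytope $P$ with $P\subseteq K\subseteq sP$.

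A universal bound for general bodies has to take into account that the cross-polytope $\B_1^d$ needs only $2d$ queries. It is natural to ask whether hidden cross-polytopes are the only source of savings, and how much they save. For an origin-symmetric convex body $K$ and $D\ge1$, let $\kappa_D(K)$ be the largest $k$ for which some linear map $\pi\colon\R^d\to\R^k$ satisfies
\[
 D^{-1}\B_1^k\subseteq\pi K\subseteq\B_1^k .
\]
In terms of the rows $x_1,\dots,x_k$ of $\pi$ and the support function $h_K$, this reads
\begin{equation}\label{eq:cube}
 D^{-1}\max_i|c_i|\le h_K\Big(\sum_i c_ix_i\Big)\le\max_i|c_i|\qquad\text{for all }c\in\R^k .
\end{equation}
So $\kappa_D(K)$ is the largest dimension of a $D$-isomorphic copy of $\ell_\infty^k$ in the normed space $(\R^d,h_K)$.

If $K$ has $N$ vertices, this space is a subspace of $\ell_\infty^N$. Our question is therefore the quantitative form of \emph{Pisier's dichotomy problem}~\cite{Pis81}: how large a copy of $\ell_\infty^k$ must a $d$-dimensional subspace of $\ell_\infty^N$ contain, in terms of $d/\log N$?

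\subsection{Results of This Paper}

Unless stated otherwise, bodies and polytopes are full-dimensional, and symmetric means symmetric about the origin. The letters $c,C$ denote positive absolute constants that may change between occurrences. Logarithms are natural, $|\cdot|$ is the Euclidean norm, $\B$ is its unit ball, and $\eps_i$ are independent uniform signs.

\paragraph{Cross-Polytope Images.} Our main result is the following.

\begin{theorem}\label{thm:main}
Let $r\ge2$ and $0<\theta\le1/2$. Every symmetric polytope $P\subseteq\R^d$ with at most $e^{d/r}$ vertices satisfies
\[
 \kappa_{C/\theta^2}(P)\ \ge\ c\,\theta^4\min\Big\{r^{1-\theta},\ \sqrt r\;d^{\,c/\log r}\Big\}.
\]
\end{theorem}

In particular, a subspace of $\ell_\infty^N$ of dimension $r\log N$ contains $\ell_\infty^k$ with $k\ge c\theta^4r^{1-\theta}$ and distortion $C/\theta^2$, once $N$ is large enough in terms of $r$.

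\paragraph{Matching Examples and a Phase Transition.} Both terms of the minimum are necessary.

\begin{theorem}\label{thm:examples}
Let $D\ge1$, $d\ge 3$ and $6\le r\le d/(4\log d)$. There is a symmetric polytope $P\subseteq\R^d$ with at most $e^{d/r}$ vertices and
\[
 \kappa_D(P)\ \le\ CD^5\min\Big\{r,\ \sqrt{r\log r}\;d^{\,2\log(8D)/\log r}\Big\}.
\]
\end{theorem}

Write $k_D(d,r)$ for the minimum of $\kappa_D(P)$ over all these polytopes. Fix a sufficiently large $D$ and let $r\to\infty$ in the range of Theorem~\ref{thm:examples}. The two theorems give
\[
\begin{aligned}
 \Omega\big(r^{1-C/\sqrt D}\big)\le k_D(d,r)&\le O(r) &&\text{if }\log r\le c\sqrt{\log d},\\
 k_D(d,r)&=r^{1/2+o(1)} &&\text{if }\log r/\sqrt{\log d}\to\infty .
\end{aligned}
\]
Thus the answer to Pisier's problem is not governed by the ratio $d/\log N$ alone.

\paragraph{Universal Hardness for All Symmetric Bodies.}
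Fix $s$ and $\theta$, and let $k=\kappa_{Cs/\theta^2}(K)$. We show that a randomized containment algorithm for $K$ with $q\ge d$ queries must have $\log q=\Omega(d/k^2)$. If $k\le\exp(c\sqrt{\log d})$, it must have $\log q=\Omega(d/k^{1+2\theta})$ (Corollary~\ref{cor:queries}). This holds even if the algorithm knows $K$ completely and has unlimited running time. Theorem~\ref{thm:examples} shows that the exponents $2$ and $1$ cannot be lowered.

\subsection{Related Work}

\paragraph{The Dichotomy Problem.}
Pisier's conjecture, as stated in~\cite{Naor}, is that $k_D(d,r)\to\infty$ when $r\to\infty$. For $N=O(d)$, Figiel and Johnson~\cite{FJ} found the order $\sqrt d$. Bourgain~\cite{Bou} treated dimensions $d$ that exceed a power of $\log N$. Schechtman and Tomczak-Jaegermann~\cite{ST} obtained almost isometric copies of dimension $\Omega(\sqrt d/(\log N\log\log N))$, which is informative only for $\log N<\sqrt d$.

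The conjecture itself is proved in the recent note~\cite{PD}, and we claim no priority for it. That note also contains a quantitative statement, whose rate we have not compared with ours. Our argument does not use it. What we believe to be new are the exponent $1-\theta$, the example that forces the exponent $1/2$ for all $r\ge\exp(\omega(\sqrt{\log d}))$, and the resulting transition.

\paragraph{Techniques.}
Maurey's empirical method~\cite{Pis81} shows that a polytope with few vertices contains points whose random signed sums are long. The classical passage from such points to vectors as in~\eqref{eq:cube} loses the $K$-convexity constant. This can be of order $\log d$, which is too much when $r$ is bounded.

We avoid the loss by combining Pisier's regular $M$-ellipsoids~\cite{Pis89} with the idea, familiar from the proof of his $K$-convexity bound~\cite{Pis80}, of isolating the linear part of a function by a signed average of noise operators. The last step, from random sums to $\ell_\infty^k$, follows Alon and Milman~\cite{AM} and Talagrand~\cite{Tal}. Our second example is a multiscale version of the Figiel--Johnson obstruction, built on a Kashin subspace~\cite{Kas}.

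\section{Cross-Polytope Images of a Polytope with Few Vertices}\label{sec:main}

This section proves Theorem~\ref{thm:main}. Let $P$ be a symmetric polytope with $N\le e^{d/r}$ vertices, and write $\|x\|=h_P(x)$. For a symmetric convex body $W$, we write $W^\circ$ for its polar and $\|y\|_W=h_{W^\circ}(y)$ for its gauge.

\subsection{The Sampling Construction}

We obtain the vectors in~\eqref{eq:cube} from independent copies of one random vector. Call a symmetric, finitely supported random vector $x$ \emph{$(m,\alpha)$-good}, for $\alpha>0$, if its independent copies $x_1,\dots,x_m$ satisfy
\begin{equation}\label{eq:good}
 \E\|x\|\ge\alpha,\qquad \E\|x_1+\dots+x_m\|\le1,\qquad \max_{f\in P}\E|\ip fx|\le\frac1m .
\end{equation}

\begin{proposition}[Sampling guarantee]\label{prop:sampling}
There is an absolute constant $r_0$ such that the following holds for $r\ge r_0$ and $0<\theta\le 1/2$. If $\kappa_{48}(P)<r$, then there is an $(m,c\theta^2)$-good vector with
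\[
 m\ge c\min\big\{r^{1-\theta},\ \sqrt r\,d^{\,c/\log r}\big\}.
\]
\end{proposition}

The next lemma is standard, and we include its proof in Appendix~\ref{app}.

\begin{lemma}\label{lem:extract}
If there is an $(m,\alpha)$-good vector, then $\kappa_{12/\alpha}(P)\ge\alpha^2m/288$.
\end{lemma}

These two statements imply Theorem~\ref{thm:main}. For $r<r_0$ it follows from $\kappa_1(P)\ge1$ by taking $c$ small. If $\kappa_{48}(P)\ge r$, there is nothing to prove. Otherwise we apply the lemma to the vector from the proposition.

We now outline the construction of this vector. We draw $M=\Theta(r)$ independent vertices $z_1,\dots,z_M$ of $P$ and choose a functional $G$ that norms their average. Then we put $x=\E[G\mid z_1]$. The first condition in~\eqref{eq:good} holds because the average is long.

The average stays long in the gauge of \emph{any} body $W\supseteq P$ whose volume is at most $C^d\vol(P)$. We may therefore require $G\in W^\circ$ for such a body, and the other two conditions come from the choice of $W$. For the second, $W$ makes the nonlinear part of $G$ negligible. For the third, Bessel's inequality gives $\E|\ip fx|\le M^{-1/2}$, which only allows $m=\sqrt M$. To get beyond the square root, we also force $G$ to have small variance in every direction $f\in P$. It is essential here that the vertices are independent and that their law does not depend on $W$.

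\subsection{Proof of the sampling guarantee}

We use the following theorem of Pisier~\cite[Chapter~7]{Pis89}. There is an absolute constant $C_0\ge1$ such that every symmetric convex body $P\subseteq\R^d$ has an invertible linear image satisfying
\begin{equation}\label{eq:pisier}
 \mathcal N(P,t\B)\le e^{C_0d/t}\quad\text{and}\quad \mathcal N(\B,tP)\le e^{C_0d/t}\qquad\text{for all }t\ge1 .
\end{equation}
Here $\mathcal N(A,A')$ is the least number of translates of $A'$ that cover $A$. Our statements are linearly invariant, so we assume~\eqref{eq:pisier} for $P$ itself.

For each $t\ge1$, fix a finite symmetric set $V_t\subseteq P$ with
\begin{equation}\label{eq:nets}
 P\subseteq V_t+2t\B,\qquad \log|V_t|\le 3C_0d/t .
\end{equation}
For $t\le2C_0d$, take one point of $P$ from each translate in an optimal cover, and add the negatives. For $t>2C_0d$, a single translate covers $P$. Then $P\subseteq t\B$ by symmetry, and we take $V_t=\{0\}$. From~\eqref{eq:nets} we get
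\begin{equation}\label{eq:split}
 \|x\|\le h_{V_t}(x)+2t|x|\qquad\text{for all }x .
\end{equation}
For $T\ge4$, define the Minkowski sum
\[
 S_T=\sum_{j\ge0}8^j\conv\big(V_{T^{2^j}}\big).
\]
Only finitely many summands differ from $\{0\}$.

The proof rests on three lemmas. The first supplies the independent vertices. Each vertex $v$ of $P$ corresponds to a facet $F_v$ of $P^\circ$. The \emph{cone measure}
\[
 \nu(v)=\frac{\vol(\conv(\{0\}\cup F_v))}{\vol(P^\circ)}
\]
is a symmetric probability distribution on the vertices of $P$.

\begin{lemma}[Random vertices]\label{lem:vertices}
Let $U\subseteq P^\circ$ be a symmetric convex body with $\vol(U)\ge\omega^d\vol(P^\circ)$, where $\omega>0$. Let $z_1,\dots,z_M$ be independent with law $\nu$, where $M\le\omega d/(4e\log(2N))$. Then
\[
 \E\,h_U(z_1+\dots+z_M)\ge\frac{\omega M}{4e}.
\]
\end{lemma}

The second lemma controls the linear part of a bounded function of a sum.

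\begin{lemma}[Linearization]\label{lem:linear}
Let $z_1,\dots,z_M$ be independent copies of a symmetric, finitely supported random vector. Let $G\in\R^d$ be an odd function of their sum, and put $x_i=\E[G\mid z_i]$. Suppose that $T\ge4$ and that always
\[
 \|G\|\le1,\qquad |G|\le T,\qquad h_{S_T}(G)\le1 .
\]
If $m\le M$ and $t$ are positive integers with $(m/M)^{t/2}\le T^{-3}$, then $\E\|x_1+\dots+x_m\|\le42t^2$.
\end{lemma}

In this situation the $x_i$ are independent copies of one symmetric random vector.

The third lemma shows that the convex hulls of the nets are small. Say that a set is \emph{$(a,h)$-covered} if it lies in at most $e^h$ translates of $aP$. Both parameters add under Minkowski sums. Put
\[
 m_0=\lceil4608\,r\rceil^2,\qquad \gamma=\frac1{\log_2m_0},\qquad n_0=m_0^{2\ell},
\]
where $\ell\ge21$ is a fixed integer with $2^\ell\ge4C_0+2$. Note that $n_0^{\gamma/2}=2^\ell$.

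\begin{lemma}[Small hulls]\label{lem:hulls}
Suppose that $\kappa_{48}(P)<r$. Then $\conv(V_{n^4})$ is $(n^{-\gamma/2},d/n)$-covered for every integer $n\ge n_0$.
\end{lemma}

For $n\ge n_0$ we have $\sum_{j\ge0}8^j(n^{\gamma/2})^{-2^j}\le1$ and $\sum_{j\ge0}n^{-2^j}\le2/n$. Hence the conclusion of the lemma for $n,n^2,n^4,\dots$ implies that
\begin{equation}\label{eq:ST}
 S_{n^4}\text{ is }(1,2d/n)\text{-covered}.
\end{equation}
We first deduce the proposition and then prove the three lemmas.

\begin{proof}[Proof of Proposition~\ref{prop:sampling}]
\emph{The enlarged body.} Let $T=n_0^4$ and $n_1=\lfloor d^{1/16}\rfloor$. If $n_1\ge n_0$, put $\lambda=n_1^{\gamma/2}$ and
\[
 W=P+\B+S_T+\lambda\conv(V_{n_1^4}).
\]
If $n_1<n_0$, put $\lambda=1$ and omit the last summand. In both cases
\begin{equation}\label{eq:lambda}
 c\,d^{\gamma/64}\le\lambda\le d^{1/4}.
\end{equation}
Indeed, in the first case $n_1\ge d^{1/32}$. In the second, $d<n_0^{16}$ gives $d^{\gamma/64}\le2^{\ell/2}$.

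For a positive semidefinite matrix $\Sigma$ of trace one, let $E_\Sigma=(d\Sigma)^{1/2}\B$ and $W_\Sigma=W+E_\Sigma$. We have $E_\Sigma+\B/2\subseteq\sqrt2\,(d\Sigma+I/4)^{1/2}\B$. The volumetric bound on covering numbers and the AM--GM inequality give
\[
 \mathcal N(E_\Sigma,\B)\le 8^{d/2}\det(d\Sigma+I/4)^{1/2}\le10^{d/2}.
\]
Together with~\eqref{eq:pisier}, \eqref{eq:ST} and Lemma~\ref{lem:hulls}, this shows that $W_\Sigma$ is $(5,Cd)$-covered. Thus $\vol(W_\Sigma)\le C^d\vol(P)$.

The Bourgain--Milman~\cite{BM} and Blaschke--Santal\'o inequalities state that
\[
 c^d\vol(\B)^2\le\vol(L)\vol(L^\circ)\le\vol(\B)^2
\]
for every symmetric convex body $L$. Hence $\vol(W_\Sigma^\circ)\ge\omega^d\vol(P^\circ)$ for an absolute constant $\omega>0$.

\smallskip
\emph{The functional.} Let $M=\lfloor\omega r/(8e)\rfloor$ and $\eta=\omega/(8e)$. Let $Y$ be the average of independent vertices $z_1,\dots,z_M$ with law $\nu$. Since $\log(2N)\le2d/r$, Lemma~\ref{lem:vertices} gives $\E\|Y\|_{W_\Sigma}\ge2\eta$ for every $\Sigma$.

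Consider odd functions $G=G(Y)$ from the finite support of $Y$ to $W^\circ$. They form a compact convex set, as do the matrices $\Sigma$. The function
\[
 \Psi(G,\Sigma)=\E\ip GY-\eta\,d\;\E\ip G{\Sigma G}
\]
is continuous, concave in $G$ and affine in $\Sigma$. Given $\Sigma$, choose an odd $G$ with values in $W_\Sigma^\circ\subseteq W^\circ$ and $\ip GY=\|Y\|_{W_\Sigma}$. Then $d\ip G{\Sigma G}=h_{E_\Sigma}(G)^2\le1$, so $\Psi(G,\Sigma)\ge\eta$.

By the minimax theorem, a single $G$ satisfies $\Psi(G,\Sigma)\ge\eta$ for all $\Sigma$. As $\ip GY\le1$, this $G$ has
\begin{equation}\label{eq:G}
 \E\ip GY\ge\eta,\qquad \E\ip bG^2\le\frac{|b|^2}{\eta d}\quad\text{for all }b\in\R^d .
\end{equation}

\smallskip
\emph{The three conditions.} Put $x_i=\E[G\mid z_i]$ and $m=\lfloor\min\{M^{1-\theta},\lambda\sqrt M\}\rfloor$. Since $z_1\in P$,
\[
 \E\|x_1\|\ge\E\ip{z_1}{x_1}=\E\ip YG\ge\eta .
\]

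The support function of each summand of $W$ is at most one at $G$. So $G$ meets the hypotheses of Lemma~\ref{lem:linear}. For $r\ge r_0$ we have $m_0\le r^3$ and $M\ge\sqrt r$, hence $T\le M^{48\ell}$. As $m/M\le M^{-\theta}$, the lemma applies with $t=\lceil288\ell/\theta\rceil$ and gives
\[
 \E\|x_1+\dots+x_m\|\le C/\theta^2 .
\]

Finally, let $f\in P$. We claim that $(\E\ip fG^2)^{1/2}\le C/\lambda$. If $n_1<n_0$, this follows from $\|G\|\le1$. Otherwise write $f=v+b$ with $v\in V_{n_1^4}$ and $|b|\le2d^{1/4}$. Then $|\ip vG|\le1/\lambda$, and \eqref{eq:G} and~\eqref{eq:lambda} give $(\E\ip bG^2)^{1/2}\le Cd^{-1/4}\le C/\lambda$. This proves the claim.

Since $\E G=0$, the variables $\ip f{x_i}$ are projections of $\ip fG$ onto mutually orthogonal subspaces of $L_2$. Bessel's inequality yields
\[
 \E|\ip f{x_1}|\le\Big(\frac{\E\ip fG^2}{M}\Big)^{1/2}\le\frac C{\lambda\sqrt M}\le\frac Cm .
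\]
Thus $(\theta^2/C)\,x_1$ is $(m,c\theta^2)$-good. The bound on $m$ follows from $M\ge cr$, \eqref{eq:lambda} and $\gamma\ge c/\log r$.
\end{proof}

We turn to Lemma~\ref{lem:vertices}. The idea is to tilt the uniform measure on $U$ towards the vertices, one at a time. While the tilted measure still occupies a large volume, Minkowski's inequality forces it to extend far in the direction of a fresh random vertex.

\begin{proof}[Proof of Lemma~\ref{lem:vertices}]
Let $R$ be any convex body, not necessarily symmetric. The facet $F_v$ has unit normal $v/|v|$ and distance $1/|v|$ from the origin. So the mixed volume $V(P^\circ,\dots,P^\circ,R)$ equals $\vol(P^\circ)\,\E_{v\sim\nu}h_R(v)$. Minkowski's first inequality~\cite[Section~7.2]{Sch} therefore reads
\begin{equation}\label{eq:mink}
 \E_{v\sim\nu}\,h_R(v)\ge\Big(\frac{\vol(R)}{\vol(P^\circ)}\Big)^{1/d}.
\end{equation}

Let $p=4e\log(2N)/\omega$, and let $\Phi(y)=\log\E e^{\ip yu}$ with $u$ uniform in $U$. Then $0\le\Phi\le h_U$, where the lower bound is Jensen's inequality. We claim that
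\begin{equation}\label{eq:step}
 h_U(y)\le d\quad\Longrightarrow\quad \E_{v\sim\nu}\,\Phi(y+pv)\ge\Phi(y)+\frac{p\,\omega}{4e}.
\end{equation}

Let $\mu$ be the probability measure on $U$ with density $e^{\ip yu-\Phi(y)}/\vol(U)$. This density is at most $e^d/\vol(U)$. Put
\[
 \psi(v)=\frac{\Phi(y+pv)-\Phi(y)}p=\frac1p\log\int e^{p\ip vu}\,d\mu(u),
\]
and consider the polytope
\[
 R=\Big\{u:\ \ip vu\le\psi(v)+\frac{\log(2N)}p\ \text{ for all vertices }v\text{ of }P\Big\}.
\]
By Markov's inequality, each of these $N$ constraints fails with $\mu$-probability at most $1/(2N)$. Hence $\mu(R)\ge1/2$, and
\[
 \vol(R)\ge\tfrac12e^{-d}\vol(U)\ge\Big(\frac\omega{2e}\Big)^d\vol(P^\circ).
\]
Now~\eqref{eq:mink} gives $\E_\nu\psi+\omega/(4e)\ge\omega/(2e)$, which is~\eqref{eq:step}.

Every partial sum $y=p(z_1+\dots+z_i)$ has $h_U(y)\le pM\le d$, because $U\subseteq P^\circ$. Applying~\eqref{eq:step} $M$ times, we conclude that
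\[
 p\,\E h_U(z_1+\dots+z_M)\ge\E\,\Phi\big(p(z_1+\dots+z_M)\big)\ge\frac{Mp\,\omega}{4e}.\qedhere
\]
\end{proof}

For Lemma~\ref{lem:linear}, conditioning on only $m$ of the $M$ variables makes the high-degree terms of $G$ very short in the Euclidean norm. Inequality~\eqref{eq:split} converts this into a bound on $\|\cdot\|$, with a different net for each dyadic range of degrees.

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Let $G=\sum_{A\subseteq[M]}G_A$ be the orthogonal Hoeffding decomposition, so that $\E[G\mid z_i,\,i\in I]=\sum_{A\subseteq I}G_A$. Let $H_l$ be the sum of the $G_A$ with $A\subseteq[m]$ and $|A|=l$. Since $\E G=0$, we have $H_1=x_1+\dots+x_m$.

Put $\delta=m/M$. The quantity $\E|G_A|^2$ depends only on $|A|$, and $\binom ml/\binom Ml\le\delta^l$. Therefore, for every integer $a\ge1$,
\begin{equation}\label{eq:tail}
 \sum_{l>a}\E|H_l|^2\le\delta^a\,\E|G|^2\le\delta^aT^2 .
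\end{equation}
For $u\in[0,1]$, let $H(u)=\sum_lu^lH_l$. This is the average of $\E[G\mid z_i,\,i\in I]$ over a random set $I\subseteq[m]$ that contains each element independently with probability $u$. By convexity, $\|H(u)\|\le1$ and $h_{S_T}(H(u))\le1$ always hold.

The Markov brothers' inequality says that $|g'(0)|\le2a^2\max_{[0,1]}|g|$ for all polynomials $g$ of degree at most $a$. By the Hahn--Banach theorem, there is a signed measure $\sigma_a$ on $[0,1]$ of total variation at most $2a^2$ with $\int g\,d\sigma_a=g'(0)$ for these $g$. Thus
\[
 L_a:=\int H(u)\,d\sigma_a(u)=H_1+\sum_{l>a}\Big(\int u^l\,d\sigma_a\Big)H_l .
\]
Put $t_j=2^jt$, $T_j=T^{2^j}$ and $\Delta_j=L_{t_{j+1}}-L_{t_j}$. Since $L_a=H_1$ for $a\ge m$, we have $H_1=L_t+\sum_{j\ge0}\Delta_j$, where $\|L_t\|\le2t^2$.

The measure defining $\Delta_j$ has total variation at most $10t_j^2$, and $\Delta_j$ involves only degrees above $t_j$. The definition of $S_T$ and~\eqref{eq:tail} give
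\[
 h_{V_{T_j}}(\Delta_j)\le10t_j^2\,8^{-j},\qquad
 \E|\Delta_j|\le10t_j^2\,\delta^{t_j/2}\,T\le10t_j^2\,T_j^{-2}.
\]
Applying~\eqref{eq:split} at scale $T_j$ to $\Delta_j$, and using $T\ge4$, we obtain
\[
 \E\|H_1\|\le2t^2+10t^2\sum_{j\ge0}4^j\big(8^{-j}+2T_j^{-1}\big)\le42t^2 .\qedhere
\]
\end{proof}

It remains to prove Lemma~\ref{lem:hulls}. Let $\beta(n)$ be the least constant such that
\[
 \frac1n\sum_{i=1}^n\|y_i\|\le\beta(n)\,\E\Big\|\sum_{i=1}^n\eps_iy_i\Big\|\qquad\text{for all }y_1,\dots,y_n\in\R^d .
\]
The assumption $\kappa_{48}(P)<r$ enters only through the following quantitative form of the Maurey--Pisier argument~\cite{MP}. It is also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:beta}
If $\kappa_{48}(P)<r$, then $\beta(n)\le2n^{-\gamma}$ for all $n\ge1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hulls}]
We use downward induction on $n$. For $n^4>2C_0d$, the net is $\{0\}$ and the claim is trivial. Let $n\ge n_0$, and assume the claim for all larger integers. Then~\eqref{eq:ST} holds with $n^2$ in place of $n$. By~\eqref{eq:pisier}, the body
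\[
 W=P+n^{-4}\B+S_{n^8}
\]
is therefore $(3,(C_0+2)d/n^2)$-covered.

We apply Maurey's method in the gauge of $W$. Given $y\in\conv(V_{n^4})$, let $v_1,\dots,v_M$, with $M=n^2$, be independent copies of a random point of $V_{n^4}$ with mean $y$. Put $z_i=\eps_iv_i$, and let $Y$ be the average of the $z_i$. Symmetrization gives
\[
 \E\Big\|y-\frac1M\sum_iv_i\Big\|_W\le2\,\E\|Y\|_W .
\]
Choose an odd function $G=G(Y)\in W^\circ$ with $\ip GY=\|Y\|_W$, and put $x_i=\E[G\mid z_i]$. Lemma~\ref{lem:linear} applies with $T=n^8$, $m=n$ and $t=48$. Since the $x_i$ are independent and symmetric, Lemma~\ref{lem:beta} gives
\[
 \E\|Y\|_W=\E\ip{z_1}{x_1}\le\E\|x_1\|\le\beta(n)\,\E\|x_1+\dots+x_n\|\le84\cdot48^2\,n^{-\gamma}\le\tfrac16\,n^{-\gamma/2}.
\]
The last step uses $n^{\gamma/2}\ge2^{21}$.

Consequently, every $y\in\conv(V_{n^4})$ lies in a translate of $\frac13n^{-\gamma/2}W$ centered at an average of $M$ points of $V_{n^4}$. By~\eqref{eq:nets}, there are at most $\exp(3C_0d/n^2)$ such averages. So $\conv(V_{n^4})$ is $(n^{-\gamma/2},(4C_0+2)d/n^2)$-covered. As $n\ge4C_0+2$, this completes the induction.
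\end{proof}

\subsection{Some Further Remarks}

\begin{remark}[Almost isometric copies]
James's blocking argument~\cite{Jam} turns a $D$-isomorphic copy of $\ell_\infty^k$ into a $(1+\eps)$-isomorphic copy whose dimension is a power of $k$, with exponent depending on $D$ and $\eps$. So Theorem~\ref{thm:main} contains the almost isometric form of Pisier's conjecture. Our optimality claims concern only sufficiently large constant distortion.
\end{remark}

\begin{remark}[The remaining gap]
Below the transition, our exponent tends to $1$ only as the distortion grows. For large $r$, the choice $\theta=1/\log r$ gives dimension $cr/\log^4r$ with distortion $C\log^2r$. We do not know whether dimension $cr$ can be reached there with an absolute distortion.
\end{remark}

\section{Polytopes Without Large Cross-Polytope Images}\label{sec:examples}

We prove Theorem~\ref{thm:examples} by giving one polytope for each term of the minimum.

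\subsection{An $O(r)$ Upper Bound}

Let $p=\lfloor d/(4r)\rfloor\ge1$, and split the coordinates into $g=\lceil d/p\rceil\le9r$ blocks of size at most $p$. In each block, take a symmetric $1/2$-net of the unit sphere with at most $2\cdot5^p$ points. Let $P$ be the convex hull of all these nets. It has at most $2d\cdot5^p\le e^{d/r}$ vertices, because $\log d\le d/(4r)$.

The convex hull of each net contains half the unit ball of its block. Hence $|x|/(2\sqrt g)\le h_P(x)\le|x|$. If $x_1,\dots,x_k$ satisfy~\eqref{eq:cube} for $P$, then
\[
 1\ge\E\,h_P\Big(\sum_i\eps_ix_i\Big)^2\ge\frac1{4g}\sum_i|x_i|^2\ge\frac k{4gD^2}.
\]
Thus $\kappa_D(P)\le36D^2r$.

\subsection{A Square-Root Upper Bound}

The second norm is a maximum of weighted averages of the largest coordinates, taken at a sequence of sparsity levels. Vectors that attain their norm at a sparse level are obstructed by the preceding level. Vectors that attain it at the first level are obstructed by the last level, because we work in a Kashin subspace.

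By Kashin's theorem~\cite{Kas}, there are an absolute constant $c_1>0$ and a $d$-dimensional subspace $X\subseteq\R^{2d}$ with $\sum_l|y(l)|\ge c_1\sqrt{2d}\,|y|$ for all $y\in X$. Put
\[
 \Lambda=8D,\qquad b=\lceil\Lambda^2\sqrt r\,\rceil,\qquad s_0=\Big\lceil\frac d{8r\log r}\Big\rceil,\qquad J=\lceil\log_bs_0\rceil,
\]
and let $s_j=b^{J-j}$ for $1\le j\le J$. Then $s_J=1$ and $s_j<s_{j-1}\le b\,s_j$. Let $A_j(y)$ be the mean of the $s_j$ largest absolute values of the coordinates of $y\in\R^{2d}$, and define
\[
 \|y\|=\max_{0\le j\le J}\Lambda^{-j}A_j(y).
\]
The restriction of this norm to $X$ is the support function of a $d$-dimensional symmetric polytope $P$.

The norm is a maximum of linear functionals indexed by distinct vectors in $\{0,\pm1\}^{2d}$ with at most $s_0$ nonzero entries. So $P$ has at most $(4ed/s_0)^{s_0}$ vertices. If $s_0=1$, this is at most $d^4\le e^{d/r}$. Otherwise its logarithm is at most
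\[
 \frac d{4r\log r}\,\log(32e\,r\log r)\le\frac dr,
\]
since $r\ge6$.

Suppose that $x_1,\dots,x_k\in X$ satisfy $\max_i|c_i|\le\|\sum_ic_ix_i\|\le D\max_i|c_i|$ for all $c$, which is~\eqref{eq:cube} after scaling. Let $k_j$ be the number of indices $i$ with $A_j(x_i)\ge\Lambda^j$. Then $k\le k_0+\dots+k_J$.

\begin{lemma}\label{lem:levels}
We have $k_0\le c_1^{-1}D\Lambda^J\sqrt{2d/s_0}$, and $k_j\le16D^2b$ for $1\le j\le J$.
\end{lemma}

\begin{proof}
If $A_0(x_i)\ge1$, then $|x_i|\ge\sqrt{s_0}$. So the mean absolute coordinate of $x_i$ is at least $c_1\sqrt{s_0/(2d)}$. Some coordinate $l$ therefore has $\sum_i|x_i(l)|\ge k_0c_1\sqrt{s_0/(2d)}$. For suitable signs, the left-hand side is a coordinate of $\sum_i\pm x_i$. Since $A_J$ is the maximum norm, it is at most $D\Lambda^J$. This proves the first bound.

For the second, let $S=(\sum_ix_i^2)^{1/2}$, taken coordinatewise. The norm is monotone in the absolute values of the coordinates. Khintchine's and Jensen's inequalities thus give $\|S\|\le2\,\E\|\sum_i\eps_ix_i\|\le2D$.

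Fix $j\ge1$. Let $F$ index the $s_{j-1}$ largest coordinates of $S$. Let $F'\subseteq F$ index the $s_{j+1}$ largest, with $F'=\emptyset$ if $j=J$. From $\|S\|\le2D$, $\Lambda=8D$ and $b\ge\Lambda^2$ we get
\[
 S(l)\le2D\Lambda^{j-1}=\frac{\Lambda^j}4\ \ (l\notin F),\qquad
 \sum_{l\in F'}S(l)\le\frac{s_j\Lambda^j}4,\qquad
 S(l)\le2D\Lambda^{j+1}\ \ (l\notin F').
\]
If $A_j(x_i)\ge\Lambda^j$, then some $s_j$ coordinates of $x_i$ have absolute sum at least $s_j\Lambda^j$. As $|x_i(l)|\le S(l)$, those in $F\setminus F'$ contribute at least $s_j\Lambda^j/2$. By Cauchy--Schwarz, $\sum_{l\in F\setminus F'}x_i(l)^2\ge s_j\Lambda^{2j}/4$. Summing over these $i$,
\[
 k_j\,\frac{s_j\Lambda^{2j}}4\le\sum_{l\in F\setminus F'}S(l)^2\le2D\Lambda^{j+1}\sum_{l\in F}S(l)\le4D^2\Lambda^{2j}s_{j-1}.
\]
The claim follows from $s_{j-1}\le b\,s_j$.
\end{proof}

Since $J\le1+2\log d/\log r$, we have $J\le\Lambda^J\le8D\,d^{\,2\log(8D)/\log r}$. Also $2d/s_0\le16r\log r$ and $b\le128D^2\sqrt r$. Lemma~\ref{lem:levels} now gives
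\[
 \kappa_D(P)\le CD^5\sqrt{r\log r}\;d^{\,2\log(8D)/\log r},
\]
which completes the proof of Theorem~\ref{thm:examples}.

\section{Universal Lower Bounds for Containment}\label{sec:containment}

We use the reductions in~\cite[Proposition~5.1]{ERRS}, where $s\ge1$ is rational and outer bodies contain the origin in their interior. In one direction, a polytope $P\subseteq K\subseteq sP$ with $N$ vertices gives a containment algorithm with $N$ queries. In the other, suppose that a randomized algorithm makes at most $q$ queries and is correct with probability at least $2/3$ for every $Q$. Then there is such a polytope with $O(qd\log(2q))$ vertices.

\begin{corollary}\label{cor:queries}
Let $K\subseteq\R^d$ be a symmetric convex body, $0<\theta\le1/2$ and $k=\kappa_{Cs/\theta^2}(K)$. Suppose that a randomized algorithm solves $(K,Q)$\textup{\textsc{-Gap-Containment}} with factor $s$ for every $Q$, with probability at least $2/3$ and at most $q\ge d\ge2$ queries. Then
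\[
 \log q\ge c_\theta\,\frac d{k^2},\qquad\text{and}\qquad
 \log q\ge c_\theta\,\frac d{k^{1+2\theta}}\quad\text{if }k\le\exp\big(c\sqrt{\log d}\big),
\]
where $c_\theta>0$ depends only on $\theta$.
\end{corollary}

\begin{proof}
Take the polytope from the reduction and add the negatives of its vertices. This gives a symmetric polytope $P\subseteq K\subseteq sP$ with $N$ vertices, where $\log N\le C\log q$. Put $r=d/\log N$. It suffices to bound $r$ from above, so we may assume that $r\ge2$ and that $d$ is large in terms of $\theta$.

The inclusions give $\kappa_{sD}(K)\ge\kappa_D(P)$ for every $D$. Theorem~\ref{thm:main} therefore yields
\[
 k\ge c\theta^4\min\big\{r^{1-\theta},\ \sqrt r\,d^{\,c/\log r}\big\}\ge c\theta^4\sqrt r ,
\]
which is the first bound.

If $\log k\le c'\sqrt{\log d}$, the same inequality gives $\log r\le3c'\sqrt{\log d}$. For a small absolute constant $c'$, this implies $d^{\,c/\log r}\ge\sqrt r$. The minimum is then $r^{1-\theta}$, and the second bound follows from $1/(1-\theta)\le1+2\theta$.
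\end{proof}

\paragraph{Optimality of the Exponents.}
Fix $s$ and $\theta$, and let $K$ be one of the polytopes of Section~\ref{sec:examples} with $D=Cs/\theta^2$. Querying its vertices decides containment exactly, with $\log q\le d/r$. The first polytope has $k=\Theta(r)$, so $\log q=O(d/k)$. If $\log r/\sqrt{\log d}\to\infty$, the second has $k=r^{1/2+o(1)}$, so $\log q\le d/k^{2-o(1)}$.

\paragraph{Implications for Zonotopes.}
The support function of a zonotope $Z$ is an $\ell_1$-norm. Khintchine's and Minkowski's inequalities give $\E\,h_Z(\sum_i\eps_ix_i)\ge(\frac12\sum_ih_Z(x_i)^2)^{1/2}$, and hence $\kappa_D(Z)\le2D^2$. For fixed $\theta$ and $s\le\exp(c\sqrt{\log d})$, Corollary~\ref{cor:queries} thus gives $\log q=\Omega(d/s^{2+4\theta})$. The sampler of~\cite{ERRS} achieves $\log q=O(d/s^2)$ in this range. So, up to $\theta$, the trade-off for zonotopes in this range is explained by the size of their cross-polytope images. The exponent $1/2$ in Theorem~\ref{thm:main} would only have given $d/s^4$.

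\appendix
\section{Omitted Proofs from Section~\ref{sec:main}}\label{app}

As in Section~\ref{sec:main}, we write $\|x\|=h_P(x)$.

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Let $w=\max_{f\in P}\sum_{i\le m}|\ip f{x_i}|$. Symmetrization and the contraction principle~\cite[Chapter~4]{LT} give
\[
 \E w\le m\max_{f\in P}\E|\ip fx|+2\,\E\max_{f\in P}\sum_i\eps_i|\ip f{x_i}|\le1+2\,\E\Big\|\sum_i\eps_ix_i\Big\|\le3 .
\]
So $\frac1m\sum_i\|x_i\|-\alpha w/3$ has nonnegative expectation. It vanishes when $w=0$, and hence it is nonnegative for some outcome with $w>0$. Fix this outcome and scale it so that $w=1$.

Every $\|x_i\|$ is now at most one. So the set $I=\{i:\|x_i\|\ge\alpha/6\}$ has at least $\alpha m/6$ elements. For $i\in I$, choose $f_i\in P$ with $\ip{f_i}{x_i}=\|x_i\|$.

Form $I'\subseteq I$ by keeping each index independently with probability $\alpha/24$, noting that $\alpha\le1$. Let $I''$ consist of those $i\in I'$ with
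\[
 \sum_{j\in I'\setminus\{i\}}|\ip{f_i}{x_j}|\le\frac\alpha{12}.
\]
By Markov's inequality, an index of $I'$ belongs to $I''$ with conditional probability at least $1/2$. Hence $|I''|\ge\alpha^2m/288$ for some choice.

Let $c$ be supported on $I''$, with largest absolute entry $|c_i|$. Testing against $f_i$ and using $w=1$, we obtain
\[
 \frac\alpha{12}\,|c_i|\le\Big\|\sum_jc_jx_j\Big\|\le|c_i| .
\]
This is~\eqref{eq:cube} with $D=12/\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:beta}]
Let $m=\lceil4608\,r\rceil$, so that $m_0=m^2$. We first show that $\beta(m_0)\le1/2$. Otherwise there are $y_1,\dots,y_{m_0}$ with mean norm at least $1/2$ and $\E\|\sum_i\eps_iy_i\|\le1$. Let $x=\eps y_\iota/2$, where the sign $\eps$ and the index $\iota$ are independent and uniform. Then $\E\|x\|\ge1/4$.

For $f\in P$, Khintchine's inequality gives $\sum_i\ip f{y_i}^2\le4$, and so $\E|\ip fx|\le1/m$. Next, condition on the indices of $m$ independent copies of $x$. By the contraction principle, the expected norm of their sum is at most half the largest multiplicity of an index. This multiplicity is at most one plus the number of colliding pairs, so its expectation is at most $3/2$.

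Thus $x$ is $(m,1/4)$-good. Lemma~\ref{lem:extract} gives $\kappa_{48}(P)\ge m/4608\ge r$, a contradiction.

Passing to a random subfamily shows that $\beta$ is nonincreasing. Splitting $nn'$ vectors into $n'$ groups of size $n$, and giving each group an extra random sign, shows that $\beta(nn')\le\beta(n)\beta(n')$. Therefore
\[
 \beta(n)\le2^{-\lfloor\log n/\log m_0\rfloor}\le2n^{-\gamma}.\qedhere
\]
\end{proof}

\end{document}
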